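\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\expand}{Exp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mult}{mult}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title{Global Unmarked Rigidity for One-Dimensional Expanding Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
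\noindent Let $2\le r\le\infty$. We show that a generic $C^r$ expanding circle map of prime degree is determined up to $C^r$ conjugacy, among all $C^r$ expanding maps, by the unordered lists of its multipliers of each period. In composite degree we describe the isospectral class of a generic map exactly; it is infinite unless the degree is a prime power. Inside an open and dense set of maps the pressure function alone suffices, so generic expanding maps are multifractally rigid. For real-analytic maps both results hold throughout this open and dense set. The proof recovers the homoclinic orbits of the least expanding periodic orbit from the behavior of the pressure at low temperature.
\end{abstract}

\section{Introduction}

For $r\in\{2,3,\dots,\infty,\omega\}$, let $\expand^r(S^1)$ denote the set of $C^r$ maps $f$ of $S^1=\R/\Z$ with $f'>1$ everywhere. Any two such maps of the same degree are topologically conjugate \cite{Shub}. A conjugacy pairs off, or \emph{marks}, their periodic points, and the marked multipliers classify the maps smoothly (see \cite{SS,dlL}):

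\begin{theorem}\label{thm:marked}
A topological conjugacy $h$ between $f,g\in\expand^r(S^1)$ is a $C^r$ diffeomorphism exactly when $(f^n)'(x)=(g^n)'(h(x))$ for all $n$ and all $x\in\fix(f^n)$.
\end{theorem}

O'Hare \cite{OHare} proved a finite version: if the marked multipliers agree at one period $N$, then the maps are smoothly conjugate up to an error exponentially small in $N$. Here we ask what remains when there is no marking. The data are then the multisets
$$M_n(f)=\{(f^n)'(x): x\in\fix(f^n)\},\qquad n\ge1.$$
For rational maps other than flexible Latt\`es maps, McMullen \cite{McM} showed that such data leave finitely many conjugacy classes, and Ji and Xie \cite{JX2} showed that generically they leave one. For smooth expanding maps the known rigidity results are local. Drach and Kaloshin \cite{DK} proved that, for large $r$, a prevalent $C^r$ map is smoothly conjugate to every sufficiently close map with the same set of multipliers. They also found isospectral maps which are not smoothly conjugate. DeWitt, Durham, Marshall Reber and O'Hare \cite{DDRO} proved a local theorem for negatively curved metrics. Both works use exponential separation of the spectrum and closeness of the two systems.

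A much coarser invariant is the pressure function
$$P_f(s)=\lim_{n\to\infty}\frac1n\log\sum_{x\in\fix(f^n)}\big((f^n)'(x)\big)^{-s},\qquad s\in\R,$$
which carries the same information as the multifractal spectrum of Lyapunov exponents. Recovering a system from such spectra is the \emph{multifractal rigidity} problem of Barreira, Pesin and Schmeling \cite{BPS}. The positive results of \cite{BPS} and of Pollicott and Weiss \cite{PW} concern piecewise linear maps and locally constant potentials.

Both problems have an obstruction. If $f$ has degree $d$ and lift $F$, and $w$ is a positive integer, then $f_w(x)=F(wx)/w \bmod 1$ is a finite cover of $f$ with the same pressure function. If $w$ divides a power of $d$, then $w$ is prime to $d^n-1$. The covering is then a bijection $\fix(f_w^n)\to\fix(f^n)$, so $M_n(f_w)=M_n(f)$. We say that $g$ is \emph{$C^r$ equivalent} to $f$ if it is conjugate to some $f_w$, with $w$ dividing a power of $d$, by a $C^r$ diffeomorphism of either orientation. The map $x\mapsto F^{-1}(dx)$ conjugates $f_d$ to $f$, so in prime degree equivalence is just $C^r$ conjugacy. Our main result says that typically there is no other obstruction.

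\begin{theorem}\label{thm:main}
There are sets $\cR\subset\cU\subset\expand^2(S^1)$ with the following properties. For every $2\le r\le\infty$, the set $\cU\cap\expand^r(S^1)$ is open and dense in $\expand^r(S^1)$, and $\cR\cap\expand^r(S^1)$ is residual. Let $f,g\in\expand^r(S^1)$, and suppose either that $r\le\infty$ and $f\in\cR$, or that $r=\omega$ and $f\in\cU$. Then the following are equivalent:
\begin{enumerate}
\item[(a)] $M_n(g)=M_n(f)$ for all $n$;
\item[(b)] $g\in\cU$ and $P_g=P_f$;
\item[(c)] $g$ is $C^r$ equivalent to $f$.
\end{enumerate}
\end{theorem}

The sets $\cU$ and $\cR$ are explicit (Definition \ref{def:UR}). In (a) the map $g$ is arbitrary: it need not be generic or close to $f$, and no separation of multipliers is assumed. Our data do retain the period $n$, which the local theorem of \cite{DK} does not need. Because of the covers $f_w$, the condition $g\in\cU$ cannot simply be deleted from (b).

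The key step is Theorem \ref{thm:pressure}. Each orbit homoclinic to the least expanding periodic orbit has a cost, namely its excess of expansion, and the pressure function detects these costs. In Section 2 we recover the map from the way the costs accumulate. Theorem \ref{thm:pressure} is proved in Section 3, and genericity in Section 4. For the latter we need a periodic orbit of least Lyapunov exponent to exist for a dense set of maps. Jenkinson and Morris \cite{JM} conjectured that this is generic for every $r\ge2$, and Huang, Xu and Yang \cite{HXY} proved it for $r=2$. The appendix proves it for every $r$, for the orientation-preserving maps considered here.

Asymptotics near homoclinic orbits have been used in other rigidity problems, for example in \cite{DKL,JX1}. The leading exponential rate of the pressure at low temperature was related to costs in \cite{BLL,LM}; we need the expansion to all orders.

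\section{Unmarked Rigidity}

Let $\beta=\beta(f)$ be the least Lyapunov exponent of an $f$-invariant probability measure. By Ma\~n\'e's lemma \cite{CLT} there is a Lipschitz function $V$, called a \emph{sub-action}, such that
$$\Phi_V:=\log f'-\beta+V-V\circ f\ge0.$$
Its Lipschitz constant can be taken locally uniform in $f\in\expand^2(S^1)$.

Given a periodic orbit $O$, fix $\rho>0$ so small that $f$ uniformly expands the distance to $O$ on the closed $\rho$-neighborhood of $O$. Put $N_n(x)=\#\{0\le i<n:\dist(f^ix,O)>\rho\}$.

\begin{definition}
The map $f$ is \emph{locked} if it has a periodic orbit $O$ of exponent $\beta$ such that, for some $\kappa,C>0$ and all $x$ and $n$,
\begin{equation}\label{eq:locked}
\log(f^n)'(x)-n\beta\ge\kappa N_n(x)-C.
\end{equation}
\end{definition}

This property does not depend on the small number $\rho$. For $x\in\fix(f^n)$ we call the left side of \eqref{eq:locked} the \emph{defect} of $x$. Passing to multiples of $n$ shows that the defect is at least $\kappa N_n(x)$. In particular it is at least $\kappa$ when $x\notin O$.

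Let $f\in\expand^r(S^1)$ be locked, let $q$ be the period of $O$, and put $\lambda=e^{q\beta}$. Fix $p\in O$. The Koenigs--Sternberg linearization of a lift of $f^q$ gives a $C^r$ covering $\pi:\R\to S^1$ with
$$\pi(0)=p,\qquad \pi(\lambda y)=f^q(\pi(y)).$$
It is unique up to a linear change of $y$. From now on $F$ is a lift of $f$ under $\pi$, and $\tau$ generates the deck group. Let $G=\langle F,\tau\rangle$. Since $f$ is topologically conjugate to $x\mapsto dx$, some homeomorphism $H$ of $\R$ conjugates $F$ to $t\mapsto dt$ and $\tau$ to $t\mapsto t+1$. It therefore conjugates $G$ to
$$\{t\mapsto d^nt+w:\ n\in\Z,\ w\in\Z[1/d]\}.$$
We call this the \emph{affine model}, and write $n(B)$ for the exponent $n$ of $B\in G$. The stabilizer of $0$ in $G$ is generated by $A(y)=\lambda y$, and $n(A)=q$. The orbit $\Xi=G(0)$ is dense. It consists of the $y$ for which $\pi(y)$ eventually falls on $O$.

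Define the additive cocycle
$$c(B,y)=\beta\, n(B)-\log B'(y).$$
Since $c(A,\cdot)=0$, the \emph{cost} $c(\xi)=c(B,0)$ of a point $\xi=B(0)\in\Xi$ is well defined, and
\begin{equation}\label{eq:cocycle}
c(B\xi)=c(\xi)+c(B,\xi),\qquad c(\lambda\xi)=c(\xi).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $f$ be locked.
\begin{enumerate}
\item[(i)] The number $c_0=\inf\{c(\xi):\xi\in\Xi\setminus\{0\}\}$ is positive.
\item[(ii)] If $y\notin\Xi$, then $\sup_{B\in G}c(B,B^{-1}y)=\infty$, and $y$ is not a limit of points of bounded cost.
\item[(iii)] If $B\in G$ fixes $y$, with $n(B)>0$ and $c(B,y)=0$, then $y\in\Xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $B^{-1}$ is a lift of $f^n$, the chain rule gives
\begin{equation}\label{eq:chain}
c(B,B^{-1}y)=\log(f^n)'(\pi y)-n\beta+\log|\pi'(y)|-\log|\pi'(B^{-1}y)|.
\end{equation}
Every nonzero $\xi\in\Xi$ equals $B(0)$ for such a $B$. For large $m$ the map $A^{-m}B$ has a fixed point $y_m\ne0$, and $y_m\to0$. By \eqref{eq:chain}, $c(B,y_m)$ is the defect of the periodic point $\pi(y_m)\notin O$. Thus $c(\xi)$ is a limit of such defects, and $c(\xi)\ge\kappa$.

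For (ii), choose the lift so that $B^{-1}y$ lies in a fixed fundamental domain. If $y\notin\Xi$, then $N_n(\pi y)\to\infty$. Moreover, for each $n$ we have $N_n(\pi\xi)\ge N_n(\pi y)$ when $\xi$ is close to $y$. Both claims now follow from \eqref{eq:locked} and \eqref{eq:chain}.

In (iii), $F^jBF^{-j}$ is a lift of $f^{n(B)}$ for large $j$. So $\pi(F^jy)$ is periodic with zero defect, and lies in $O$.
\end{proof}

An \emph{excursion} is a class $e\in(\Xi\setminus\{0\})/\lambda^{\Z}$. Excursions correspond to orbits homoclinic to $O$. For each $e$ fix $B_e\in G$ with $B_e(0)\in e$, and put
$$x_e=B_e(0),\qquad c_e=c(B_e,0),\qquad D_e=\partial_yc(B_e,0)=-B_e''(0)/B_e'(0).$$
Another choice of $B_e$ multiplies $x_e$ and $D_e$ by powers of $\lambda$. For large integers $m_i$, called \emph{gaps}, the \emph{concatenation} $[e_1,m_1,e_2,\dots,m_{l-1},e_l]$ is the class of $B_{e_1}A^{-m_1}B_{e_2}\cdots A^{-m_{l-1}}B_{e_l}(0)$. By \eqref{eq:cocycle} its cost is
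\begin{equation}\label{eq:concat}
\sum_{i=1}^lc_{e_i}+\sum_{i=1}^{l-1}D_{e_i}x_{e_{i+1}}\lambda^{-m_i}+o(\lambda^{-\min m_i}).
\end{equation}

\begin{lemma}\label{lem:compact}
Every sequence of distinct excursions of bounded cost has a subsequence consisting of concatenations of fixed excursions $e_1,\dots,e_l$, where $l\ge2$, with all gaps tending to infinity.
\end{lemma}

\begin{proof}
Choose representatives $\xi_k$ with $1\le|\xi_k|<\lambda$. By Lemma \ref{lem:basic}(ii), after passing to a subsequence and multiplying by a power of $\lambda$, they converge to some $x_{e_1}$ and differ from it. Then $\eta_k=B_{e_1}^{-1}\xi_k$ is nonzero, tends to $0$, and has cost $c(\xi_k)-c_{e_1}+o(1)$. If the class of $\eta_k$ is constant along a subsequence, we are done. Otherwise we repeat the argument with $\eta_k$. The process stops because $c_0>0$.
\end{proof}

Let $\cC\subset[c_0,\infty)$ be the additive semigroup generated by the $c_e$. Put $\cC_2=\cC+\cC$ and $\cC_3=\cC+\cC_2$. By Lemma \ref{lem:compact} these sets are closed, the accumulation points of $\cC$ lie in $\cC_2$, and those of $\cC_2$ lie in $\cC_3$. Call $v\in\cC\setminus\cC_2$ \emph{indecomposable}. Such a $v$ is isolated in $\cC$, and the number $\mult(v)$ of excursions of cost $v$ is finite and positive. The indecomposable values generate $\cC$, and $c_0$ is one of them.

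\begin{definition}\label{def:UR}
Let $\cU$ be the set of locked maps having a unique excursion $e_0$ of cost $c_0$. Let $\cR$ be the set of $f\in\cU$ which satisfy the following, for some $p\in O$ and with $\pi'(0)=1$.
\begin{enumerate}
\item[(R1)] The costs $c_e$ are linearly independent over $\Q$.
\item[(R2)] The family consisting of $\lambda$, all $x_e$ and all $D_e$ is algebraically independent over $\Q$.
\item[(R3)] The quantity $\partial_yc(B_{e_0},t)-D_{e_0}+\frac12D_{e_0}^2t$ is not $o(t)$ along $t=\lambda^{-m}x_{e_0}$, $m\to\infty$.
\item[(R4)] Distinct periodic orbits have distinct Lyapunov exponents.
\end{enumerate}
\end{definition}

The next theorem is the only way in which we use the pressure, apart from $P_f(0)=\log d$. Its proof occupies Section 3.

\begin{theorem}\label{thm:pressure}
Let $f$ and $g$ be locked, with $P_f=P_g$. Then $\beta_f=\beta_g$, $\cC_f=\cC_g$, and $\mult_f(v)/q_f=\mult_g(v)/q_g$ for every indecomposable $v$.
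\end{theorem}

The following two lemmas show that $(\Xi,c)$ determines $G$, and that $G$ determines $f$ up to equivalence.

\begin{lemma}\label{lem:symmetry}
Let $f\in\cU$. Let $h$ be an increasing $C^1$ diffeomorphism of $\R$ such that $h(\Xi)\subset\Xi$ and $c\circ h-c+\log h'$ is constant on $\Xi$. Then $h\in G$.
\end{lemma}

\begin{proof}
The hypothesis holds for elements of $G$ and is preserved by composition, so we may assume $h(0)=0$. The constant is then $\log h'(0)$, and $c(h(\lambda^{-m}x_{e_0}))\to c_0$. Hence $h(\lambda^{-m}x_{e_0})\in e_0$ for large $m$, which gives $h'(0)\in\lambda^\Z$. After composing with a power of $A$, we have $h'(0)=1$ and the constant is zero. We show that the nonempty closed set $Y=\{y:h(y)=y,\ h'(y)=1\}$ is open, so that $h$ is the identity.

Suppose that $y\in Y$ is not interior to $Y$. Then there are open intervals $I_k$ shrinking to $y$ such that $h$ fixes an endpoint of $I_k$ but no point of $I_k$. For $z\in I_k$ we have $h'(z)=1+o(1)$ and $h(z)-z=o(|I_k|)$. Choose lifts $C_k\in G$ of iterates of $f$ such that the intervals $C_k(I_k)$ lie in a bounded set and have length bounded below. Along a subsequence they contain a common point $\xi\in\Xi$. Put $z_k=C_k^{-1}\xi$ and $\eta_k=C_k(hz_k)\ne\xi$. Bounded distortion gives $\eta_k\to\xi$ and
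$$c(\eta_k)-c(\xi)=c(C_k,hz_k)-c(C_k,z_k)-\log h'(z_k)\to0.$$
On the other hand, if $\xi=B(0)$, then $c(\eta_k)=c(B,B^{-1}\eta_k)+c(B^{-1}\eta_k)\ge c(\xi)+c_0-o(1)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:group}
If $f,g\in\expand^r(S^1)$ are locked maps of degree $d$ and $G_f=G_g$, then $g$ is $C^r$ equivalent to $f$.
\end{lemma}

\begin{proof}
The map $g$ is $C^r$ conjugate to the map induced by $F_g$ on $\R/\langle\tau_g\rangle$. This remains true if we conjugate the pair $(F_g,\tau_g)$ in $G$, invert $\tau_g$, or multiply $F_g$ by a power of $\tau_g$.

In the affine model of $f$, the elements without fixed points are the nontrivial translations. The conjugates of $\tau_g$ generate all of them, so $\tau_g$ is the translation by a unit $w$ of $\Z[1/d]$. We may arrange that $w$ is a positive integer, and it then divides a power of $d$. The relation $F_g\tau_gF_g^{-1}=\tau_g^d$ gives $n(F_g)=1$. Since $\Z[1/d]=(d-1)\Z[1/d]+w\Z$, we may also arrange that $F_g=F_f$. The map induced by $F_f$ on $\R/\langle\tau_f^w\rangle$ is $C^r$ conjugate to $f_w$.
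\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The genericity statements are proved in Section 4, and we have seen that (c) implies (a).

Assume (a). Then $P_g=P_f$ and $\beta_g=\beta_f$. The number of points of zero defect in $\fix(g^n)$ is $q$ if $q$ divides $n$, and zero otherwise. These points therefore form one orbit $O_g$ of period $q$. All other defects are at least $\kappa$. Let $V$ be a sub-action for $g$, and fix a small $\varepsilon>0$. There is an $L$ such that among any $L$ visits of a $g$-orbit outside the $\rho$-neighborhood of $O_g$, two are $\varepsilon$-close. The segment between them is shadowed by a periodic orbit other than $O_g$. Hence the sum of $\Phi_V$ over that segment is at least $\kappa-O(\varepsilon)\ge\kappa/2$. Since $\Phi_V\ge0$, the map $g$ is locked. Theorem \ref{thm:pressure} gives $\mult_g(c_0)=1$, which proves (b).

Now assume (b). The degrees agree. Theorem \ref{thm:pressure} at $v=c_0$ gives $q_f=q_g$. Thus $f$ and $g$ have the same $\lambda$, the same $\cC$, and the same multiplicities at indecomposable values. By Lemma \ref{lem:group} it suffices to show that $G_f=G_g$ after a linear change of variable. We put tildes on objects belonging to $g$, and write $\equiv$ for equality in $\R^*/\lambda^\Z$.

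We first explain how to compare accumulations of costs. Let $v\in\cC_2\setminus\cC_3$. The points of $\cC$ in a small punctured neighborhood $W$ of $v$ are indecomposable, so $f$ and $g$ have the same costs in $W$, counted with multiplicity. By Lemma \ref{lem:compact}, all but finitely many of these come from the concatenations $[e,m,e']$ with $c_e+c_{e'}=v$ and $m$ large. There are finitely many such pairs $(e,e')$, and these concatenations are distinct excursions. Consider the measures
\begin{equation}\label{eq:profile}
\frac1M\sum_{v'\in W\cap\cC,\ |v'-v|>\lambda^{-M}}\mult(v')\,\delta_{[v'-v]}\qquad\text{on }\R^*/\lambda^\Z.
\end{equation}
They are the same for $f$ and $g$. A family of costs $v+a\lambda^{-km}(1+o(1))$ with $a\ne0$ contributes $\frac1k\delta_{[a]}$ to their limit as $M\to\infty$. We call this limit the \emph{profile} at $v$.

\medskip\noindent\textbf{Case 1: $f\in\cR$.}
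By (R1), $\cC$ is the free commutative semigroup on the $c_e$. For each excursion $e$ of $f$ there is therefore exactly one excursion of $g$ with cost $c_e$. Denote its data by $\tilde B_e,\tilde x_e,\tilde D_e$. At this stage $g$ may have further excursions, with costs in $\cC_2$.

\smallskip\noindent\emph{Step 1: products.}
At $v=2c_e$ each map has a single family, and the sum in \eqref{eq:profile} has total mass $M+O(1)$ for $f$. If $\tilde D_e$ were zero, the family of $g$ would have costs $v+o(\lambda^{-m})$, and this mass minus $M$ would tend to $-\infty$. So $\tilde D_e\ne0$. Comparing profiles at $2c_e$ and at $c_e+c_{e'}$, we obtain
$$\tilde D_e\tilde x_e\equiv D_ex_e,\qquad\text{and}\qquad \tilde D_e\tilde x_{e'}\equiv D_ex_{e'}\ \text{ or }\ \tilde D_e\tilde x_{e'}\equiv D_{e'}x_e.$$
Divide the second relation by the first. For each pair $e,e'$, at least one of the two functions $\tilde x/x$ and $\tilde x/D$, with values in $\R^*/\lambda^\Z$, takes the same value at $e$ and $e'$. It follows that one of the two functions is constant.

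\smallskip\noindent\emph{Step 2: $\tilde x/D$ is not constant.}
Drop the subscript $e_0$. Put $\varphi=c(B,\cdot)$, $b=B'(0)$ and $t=\lambda^{-m}x$. The excursion $[e_0,m,e_0]$ is represented by $BA^{-m}B$, and
$$\partial_yc(BA^{-m}B,0)=D+b\lambda^{-m}\varphi'(t).$$
For large $m$, the excursion of $g$ with the same cost is the class of $\tilde B(\lambda^{-m'}\tilde x)$ for some $m'$. By \eqref{eq:concat}, $m'-m$ is eventually constant. Replacing $\tilde B$ by some $\tilde BA^j$, we may assume that $m'=m$ and $\tilde D\tilde x=Dx$. Put $\tilde b=\tilde B'(0)$. If $\tilde x/D$ were constant, we would have
$$\frac{\tilde B(\lambda^{-m}\tilde x)}{\tilde x}=1+b\lambda^{-m}\frac{\varphi'(t)}{D}$$
for large $m$, since the two sides agree modulo $\lambda^\Z$ and both tend to $1$. By Taylor's formula the left side is $1+\tilde b\lambda^{-m}(1-\frac12Dt+o(t))$. So $\tilde b=b$ and $\varphi'(t)=D-\frac12D^2t+o(t)$, contrary to (R3).

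Thus $\tilde x/x$ is constant. After a linear change of variable for $g$, we have $\tilde x_e\equiv x_e$ and $\tilde D_e\equiv D_e$ for all $e$. In particular $\Xi_f\subset\Xi_g$, and the two cost functions agree on $\Xi_f$.

\smallskip\noindent\emph{Step 3: $\Xi_g=\Xi_f$.}
Suppose that $\eta\in\Xi_g\setminus\Xi_f$, and write its cost as $v=c_{e_1}+\dots+c_{e_l}$. Take any excursion $e\notin\{e_1,\dots,e_l\}$ of $f$. The cost of $\tilde B_e(\lambda^{-n}\eta)$ is
$$v_n=c_e+v+\tilde D_e\eta\lambda^{-n}(1+o(1))\in\cC.$$
Write $v_n$ as a sum of costs of excursions of $f$. Along a subsequence, the number of these excursions is constant, and each is either constant or a concatenation as in Lemma \ref{lem:compact}. By (R1), the fixed excursions which occur are exactly $e,e_1,\dots,e_l$, counted with multiplicity.

There is at least one gap, because $v_n\ne c_e+v$. Let $m$ be the smallest. We may assume that each other gap minus $m$ is constant or tends to infinity. By \eqref{eq:concat}, $\lambda^m(v_n-c_e-v)$ converges to a nonempty sum $R$ of terms $\lambda^{-j}D_ax_{a'}$. Here $a\in\{e,e_1,\dots,e_l\}$, and at most one term has $a=e$. By (R2) we have $R\ne0$, so $D_e\eta\equiv R$. Consequently
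$$D_e\eta=D_e\xi+R',$$
where $\xi\in\Xi_f$ (possibly $\xi=0$) and $R'$ lies in the field $\mathbb F$ generated by $\lambda$, all the $x_a$, and $D_{e_1},\dots,D_{e_l}$. Since $\eta\ne\xi$, we get $D_e\in\mathbb F(\eta)$. This holds for infinitely many $e$, while $\mathbb F(\eta)$ has transcendence degree at most one over $\mathbb F$. This contradicts (R2).

So $f$ and $g$ have the same $\Xi$ and the same cost function. By \eqref{eq:cocycle} and Lemma \ref{lem:symmetry}, $G_f=G_g$.

\medskip\noindent\textbf{Case 2: $f$ and $g$ are analytic.}
Let $B$ and $\tilde B$ represent the cheapest excursions, and rescale so that $B(0)=\tilde B(0)=1$. Put $\varphi=c(B,\cdot)-c_0$, and define $\tilde\varphi$ likewise. Neither function vanishes identically, since $\varphi=0$ would give $c(B^{-1},0)=-c_0<0$. Write $\varphi(y)=ay^k+O(y^{k+1})$ with $a\ne0$.

\smallskip\noindent\emph{Step 1: $\tilde B=B$.}
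The costs near $2c_0$ are $2c_0+\varphi(\lambda^{-m})$ for $f$ and $2c_0+\tilde\varphi(\lambda^{-m})$ for $g$. Both sequences are eventually strictly monotone, so their tails agree up to a shift. Replacing $\tilde B$ by some $\tilde BA^j$ and using analyticity, we get $\tilde\varphi=\varphi$. Hence $\tilde B-1=b(B-1)$ for some $b>0$.

To see that $b=1$, put $t=\lambda^{-m}$ and $v=3c_0+\varphi(t)$. Let $c_1=\min(\cC\setminus\{c_0\})$. An element of $\cC_3$ equals $3c_0$ or is at least $2c_0+c_1$, so $v\notin\cC_3$ for large $m$. If $v$ is a sum of two costs both different from $c_0$, then both lie in the finite set $\cC\cap[0,2c_0-\frac12(c_1-c_0)]$. This happens for only finitely many $m$. For large $m$, therefore, the only families accumulating at $v$ are the concatenations of $e_0$ and $[e_0,m,e_0]$, in the two orders. With $y=\lambda^{-n}$, their costs minus $v$ are
$$\varphi(yB(t))\qquad\text{and}\qquad\varphi(y)+\varphi(tB(y))-\varphi(t).$$
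The profile at $v$ is thus
$$\tfrac1k\,\delta_{[aB(t)^k]}+\delta_{[\varphi'(0)+tB'(0)\varphi'(t)]},$$
and the same formula holds with $\tilde B$ in place of $B$. If $k\ge2$, the atom of non-integer mass gives $B(t)=\tilde B(t)$. If $k=1$, both atoms lie at $a(1+B'(0)t+O(t^2))$, which gives $B'(0)=\tilde B'(0)$. In either case $b=1$.

\smallskip\noindent\emph{Step 2: $G_f=G_g$.}
The commutator $T$ of $A$ and $B$ is a nontrivial translation in both affine models, say by $w$ and by $\tilde w$. Then $A^{-j}TA^j$ translates by $d^{-qj}w$ and by $d^{-qj}\tilde w$. It follows that $H_gH_f^{-1}$ is affine, with rational slope $\tilde w/w$. It sends the rational number $H_f(0)$ to the rational number $H_g(0)$. So in the affine model of $f$, the group $\hat G=\langle G_f,G_g\rangle$ consists of maps $t\mapsto d^nt+w'$ with $w'\in\frac1M\Z[1/d]$, for a fixed integer $M$. Thus $G_f$ has finite index in $\hat G$, and the cocycle $c$ extends to $\hat G$ by the same formula.

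Let $S\in\hat G$. Some $SA^jS^{-1}$ with $j>0$ lies in $G_f$, so $S(0)\in\Xi_f$ by Lemma \ref{lem:basic}(iii). Therefore $\hat G=G_f\hat G_0$, where $\hat G_0$ is the stabilizer of $0$. An element $S\in\hat G_0$ commutes with $A$, so it is linear. It also satisfies $S^q=A^{n(S)}$, so $c(S,\cdot)=0$. It follows that $\hat G_0$ preserves $\Xi_f$ and its cost function. Hence it preserves $e_0$, and $\hat G_0=\langle A\rangle$. This proves $\hat G=G_f$, and by symmetry $\hat G=G_g$.
\end{proof}

Let $L_f(\alpha)$ be the Hausdorff dimension of the set of points with Lyapunov exponent $\alpha$.

\begin{cor}[Multifractal rigidity]
Let $f,g$ be as in Theorem \ref{thm:main}, with $g\in\cU$. If $L_f=L_g$, then $g$ is $C^r$ equivalent to $f$.
\end{cor}

\begin{proof}
On the interior of the interval of exponents, $\alpha L_f(\alpha)=\inf_s(P_f(s)+s\alpha)$; see \cite{Weiss}. Legendre inversion gives $P_f=P_g$.
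\end{proof}

\begin{cor}
If $f\in\cR$ and $\deg g=\deg f$, then in Theorem \ref{thm:main}(a) it suffices that $M_n(f)$ and $M_n(g)$ agree as sets.
\end{cor}

\begin{proof}
The sets $\fix(f^n)$ and $\fix(g^n)$ contain equally many orbits. By (R4), each exponent therefore belongs to exactly one orbit of each map. The period of that orbit is the least $n$ for which the exponent occurs, so the multisets agree.
\end{proof}

\begin{cor}
For $f$ as in Theorem \ref{thm:main}, the maps satisfying (a) form exactly $k$ smooth conjugacy classes if $d$ is the $k$-th power of a prime. If $d$ is not a prime power, they form infinitely many.
\end{cor}

\begin{proof}
Let $w,w'$ divide a power of $d$. It suffices to show that $f_w$ and $f_{w'}$ are $C^1$ conjugate only if $w/w'\in d^\Z$. Since $\langle F,\tau^w\rangle=\langle F,\tau^{w'}\rangle=G$, a conjugacy lifts to a diffeomorphism $h$ normalizing $G$, with $h\tau^wh^{-1}=\tau^{\pm w'}$. We need only show that $h\in G$. Conjugation by $h$ preserves $n(\cdot)$, which is determined by the action of $G$ on its translations. Lemma \ref{lem:basic}(iii), applied to $hAh^{-1}$, gives $h(0)\in\Xi$, so we may assume $h(0)=0$. Then $h$ commutes with $A$, is linear, and preserves costs. It preserves $e_0$, so it is a power of $A$.
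\end{proof}

We also obtain an unmarked counterpart of the theorem in \cite{OHare}, although without a rate.

\begin{cor}
Let $f\in\cR$, let $\mathcal W\subset\cU$ be compact in the $C^2$ topology, and let $\varepsilon>0$. There is an $N_0$ such that if $g\in\mathcal W$ and $M_N(g)=M_N(f)$ for a single $N\ge N_0$, then $g$ is $\varepsilon$-close in $C^2$ to a map which is $C^2$ equivalent to $f$.
\end{cor}

\begin{proof}
By bounded distortion, for each $s$ the limit defining $P_g(s)$ is uniform on $\mathcal W$. A sequence of counterexamples with $N\to\infty$ would thus accumulate at some $g\in\mathcal W$ with $P_g=P_f$. This contradicts Theorem \ref{thm:main}.
\end{proof}

\section{Pressure at Low Temperature}

For a compactly supported distribution $\mu$ on $\R$, write $\hat\mu(s)=\langle\mu,e^{-s\,\cdot}\rangle$. Distributions are needed here because the costs accumulate.

\begin{theorem}\label{thm:expansion}
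Let $f$ be locked. For every $R>0$ there is a compactly supported distribution $\mu$, with support in $\cC$, such that
$$P_f(s)=-\beta s+\hat\mu(s)+O(e^{-Rs})\qquad(s\to+\infty),$$
and such that $\mu=\frac1q\mult(v)\,\delta_v$ near every indecomposable $v<R$.
\end{theorem}

\begin{proof}
Put $u=u(s)=P_f(s)+\beta s$. By the variational principle, $0\le u\le\log d$ for $s\ge0$. The Ruelle--Perron--Frobenius theorem \cite{Baladi} gives a fully supported measure on $S^1$ with respect to which $f$ has Jacobian $e^{P_f(s)}(f')^s$. Lift it by $\pi$ and multiply by $|\pi'|^{-s}$. The result is a Radon measure $\nu$ on $\R$ such that
\begin{equation}\label{eq:conformal}
\int\psi\,d\nu=\int\psi(By)\,e^{u\,n(B)-s\,c(B,y)}\,d\nu(y)\qquad(B\in G).
\end{equation}

\smallskip\noindent\emph{Step 1: an equation for $u$.}
Fix a smooth compactly supported function $\chi\ge0$, nonincreasing in $|y|$ and equal to $1$ near $0$. Normalize $\nu$ by $\nu(\chi)=1$. The function $\theta(y)=\chi(y)-\chi(\lambda y)$ is nonnegative, and $\sum_{m\in\Z}\theta(\lambda^my)=1$ for $y\ne0$. Taking $B=A$ in \eqref{eq:conformal} gives $\nu(\theta)=1-e^{-qu}$.

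Put $\delta=c_0/2$. By Lemma \ref{lem:basic}(i) and (ii), every $y\ne0$ admits a $B\in G$ with $c(B,B^{-1}y)>\delta$. We can therefore write $\theta$ as a finite sum of smooth functions $\theta_i\ge0$, and choose $B_i\in G$ with $c(B_i,\cdot)\ge\delta$ on $B_i^{-1}(\supp\theta_i)$. Let $J$ be a compact interval containing these sets and $\supp\chi$. Let $X$ be the space of $C^1$ functions supported in $J$. With $n_i=n(B_i)$, define
$$w_i(y)=\theta_i(B_iy)\,e^{-s\,c(B_i,y)},\qquad\psi_0=\sum_ie^{un_i}w_i,$$
and for $\psi\in X$ define
$$\cK\psi(y)=\sum_i\sum_{m\in\Z}e^{u(n_i-qm)}\,w_i(y)\,\big(\psi-\psi(0)\chi\big)(\lambda^{-m}B_iy).$$
The terms with $m$ below some fixed integer vanish. Decompose $\psi-\psi(0)\chi$ using the partition of unity $\theta_i(\lambda^m\cdot)$, and apply \eqref{eq:conformal} with $B=A^{-m}B_i$. This gives $\nu(\psi)=\psi(0)+\nu(\cK\psi)$. In the same way, $\nu(\theta)=\nu(\psi_0)$.

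Since $\psi-\psi(0)\chi$ vanishes at $0$, the last factor in the definition of $\cK\psi$ has $C^1$ norm $O(\lambda^{-m}\|\psi\|_{C^1})$ on $J$. Regard $u$ and $s$ as independent complex variables, with $u$ bounded and $\operatorname{Re}u\ge-\beta/2$. The sum over $m$ then converges geometrically, and
\begin{equation}\label{eq:bounds}
\|\cK\|,\ \|\psi_0\|_{C^1}\le
\begin{cases}C(1+|s|)e^{-\delta\operatorname{Re}s},&\operatorname{Re}s\ge0,\\ C(1+|s|)e^{C|\operatorname{Re}s|},&\operatorname{Re}s\le0.\end{cases}
\end{equation}
For large real $s$ we may thus iterate the identity for $\nu$, and $u=u(s)$ satisfies
\begin{equation}\label{eq:renewal}
1-e^{-qu}=\sum_{k\ge0}(\cK^k\psi_0)(0)=\sum_{j,k\ge0}a_{jk}(s)\,u^j.
\end{equation}
Here $a_{jk}(s)$ is the $j$-th Taylor coefficient of $(\cK^k\psi_0)(0)$ at $u=0$. The first equality shows that $u(s)=O(e^{-\delta s/2})$. Cauchy's estimate gives $|a_{jk}(s)|\le(2/\beta)^je^{-(k+1)\delta s/2}$ for large real $s$, which justifies the second.

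\smallskip\noindent\emph{Step 2: the coefficients.}
By \eqref{eq:bounds} and the Paley--Wiener--Schwartz theorem, $a_{jk}=\hat\mu_{jk}$ for a compactly supported distribution $\mu_{jk}$. Let $\cK_M$ be the operator obtained by keeping only the terms with $m\le M$. It satisfies \eqref{eq:bounds} uniformly in $M$, so the corresponding distributions converge to $\mu_{jk}$ as $M\to\infty$.

For $\eta\in\Xi$ write $\psi^\sharp(\eta)=e^{-sc(\eta)}\psi(\eta)$. By \eqref{eq:cocycle},
$$\psi_0^\sharp(\eta)=\sum_ie^{un_i}\theta_i(B_i\eta)\,e^{-sc(B_i\eta)},$$
$$(\cK_M\psi)^\sharp(\eta)=\sum_i\sum_{m\le M}e^{u(n_i-qm)}\theta_i(B_i\eta)\Big[\psi^\sharp(\xi)-\chi(\xi)e^{-sc(\xi)}\psi^\sharp(0)\Big],\qquad\xi=\lambda^{-m}B_i\eta.$$
In each nonzero term we have $B_i\eta\ne0$. By induction, $(\cK_M^k\psi_0)^\sharp(\eta)$ is a finite combination of exponentials $e^{-sv}$ with $v\in\cC$. As $\cC$ is closed, $\supp\mu_{jk}\subset\cC$.

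The subtracted terms contribute only exponents in $\cC_2$. Discard them, put $u=0$, and sum over $k$. What remains at $\eta=0$ is a sum over paths from a point $\xi\in\Xi$ to $0$, each contributing its weight times $e^{-sc(\xi)}$. The first step goes from $\xi$ to $B_i^{-1}\xi$ with weight $\theta_i(\xi)$, and these weights add up to $\theta(\xi)$. Each later step goes from a point $\eta\ne0$ to $B_i^{-1}(\lambda^m\eta)$ with weight $\theta_i(\lambda^m\eta)$, and these weights add up to $1$ once $M$ is large. Every step lowers the cost by at least $\delta$. So there are finitely many paths from $\xi$, they all reach $0$, and their total weight is $\theta(\xi)$. Since $\sum_{\xi\in e}\theta(\xi)=1$ for each excursion $e$, we conclude that
\begin{equation}\label{eq:mass}
\sum_{k\le k_0}\mu_{0k}=\mult(v)\,\delta_v\quad\text{near each indecomposable $v$, whenever }k_0\ge v/\delta.
\end{equation}

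\smallskip\noindent\emph{Step 3: solving for $u$.}
Rewrite \eqref{eq:renewal} as
$$qu=\sum_ka_{0k}+\sum_{j\ge1}\sum_ka_{jk}u^j+\sum_{j\ge2}\frac{(-qu)^j}{j!}.$$
Truncate the sums, and substitute this equation into itself finitely many times. Each substitution improves the error by a factor $O(e^{-\delta s/2})$. For large $k_0$ we obtain
$$u=\frac1q\sum_{k\le k_0}a_{0k}+Q+O(e^{-Rs}),$$
where $Q$ is a polynomial in finitely many $a_{jk}$ with no constant or linear term. Products correspond to convolutions, so $Q$ is the transform of a distribution supported in $\cC_2$. Together with \eqref{eq:mass}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pressure}]
We have $\beta=-\lim_{s\to\infty}P(s)/s$, so $\beta_f=\beta_g$. Fix $R$, and let $\mu$ be the difference of the two distributions given by Theorem \ref{thm:expansion}. The entire function $e^{Rs}\hat\mu(s)$ has exponential type. It is bounded on the positive real axis and polynomially bounded on the imaginary axis. By the Phragm\'en--Lindel\"of principle in the two quadrants, it is polynomially bounded on the right half-plane. Hence $\supp\mu\subset[R,\infty)$. As $R$ is arbitrary, every indecomposable value for either map lies in the semigroup of the other. So $\cC_f=\cC_g$, and the masses at the indecomposable values agree.
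\end{proof}

\section{Genericity}

Fix $2\le r\le\infty$. We now prove the first assertion of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:open}
The set of locked maps and the set $\cU$ are open in $\expand^2(S^1)$.
\end{lemma}

\begin{proof}
Let $f$ be locked and let $g$ be close to $f$. Let $h$ be the conjugacy near the identity with $hf=gh$, and let $\tilde\beta$ be the exponent of $h(O)$. The function
$$\psi=(\log g'\circ h-\tilde\beta)-(\log f'-\beta)$$
is uniformly H\"older, has sum zero over $O$, and tends to $0$ uniformly as $g\to f$. During a stay in the $\rho$-neighborhood of $O$, the point $j$ steps before the end is exponentially close to $O$ in $j$. The sum of $\psi$ over such a stay is therefore bounded by $q\|\psi\|_\infty+\sum_{j\ge0}\min(2\|\psi\|_\infty,C\zeta^j)$ for some $\zeta<1$. Given $\varepsilon>0$, it follows that for $g$ close enough to $f$,
$$\Big|\sum_{i<n}\psi(f^ix)\Big|\le\varepsilon\,(N_n(x)+1).$$
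So $g$ is locked. Moreover, corresponding nonzero defects have ratio between $1-\varepsilon/\kappa$ and $1+\varepsilon/\kappa$. Identify the excursions of $f$ and $g$ through the affine model. Costs are limits of defects, so they obey the same bounds. Since $c_0$ is isolated in $\cC$, uniqueness of the cheapest excursion persists.
\end{proof}

\begin{lemma}
Locked maps are dense in $\expand^r(S^1)$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:periodic} we may start from a map $f$ having a periodic orbit $O$ of exponent $\beta(f)$. As in \cite{HXY}, we lower the derivative along $O$. Choose a smooth function $v$ supported in the $\delta$-neighborhood of $O$, where $\delta<\rho$, with $v=0$ and $v'=-1$ on $O$ and $|v'|\le1$ everywhere. Put $g=f\circ(\mathrm{id}+\varepsilon v)$. The exponent of $O$ becomes $\tilde\beta=\beta+\log(1-\varepsilon)$.

Let $y_0,\dots,y_{n-1}$ be a $g$-orbit with $N$ points outside the $\rho$-neighborhood of $O$. Distances to $O$ grow geometrically inside that neighborhood, so $\sum|v(y_i)|\le C\delta(N+1)$. The points $y_i'=y_i+\varepsilon v(y_i)$ form a pseudo-orbit of $f$ with jumps $\varepsilon|v(y_i)|$. Pulling back its last point gives an $f$-orbit $(x_i)$ with $\sum|x_i-y_i'|\le C\varepsilon\delta(N+1)$. Since $f$ has a sub-action, the sums of $\log f'-\beta$ along its orbits are bounded below. Each term $\log(1+\varepsilon v'(y_i))-\log(1-\varepsilon)$ is nonnegative, and is at least $\varepsilon$ outside $\supp v$. Therefore
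$$\log(g^n)'(y_0)-n\tilde\beta\ge\varepsilon N-C\varepsilon\delta(N+1)-C,$$
with $C$ independent of $\delta$ and of small $\varepsilon$. Fix $\delta<1/(2C)$. Then $g$ is locked for all small $\varepsilon>0$.
\end{proof}

Near a locked map, normalize $\pi'(0)=1$ and keep each $B_e$ fixed in the affine model. Then $\lambda$ and $B_e$ depend continuously on $f$, the latter in the $C^r$ topology on compact sets. The next lemma lets us perturb one excursion at a time.

\begin{lemma}\label{lem:perturb}
Let $f$ be locked and let $e,e_1,\dots,e_k$ be distinct excursions. There are a point $z\in S^1$ and a local $C^r$ diffeomorphism $\Theta$ with $\Theta(z)=x_e$ such that the following holds. If $\psi$ is a diffeomorphism close to the identity and supported near $z$, then passing from $f$ to $f\circ\psi^{-1}$ leaves $\lambda$ and the germs at $0$ of the $B_{e_i}$ unchanged. It replaces $B_e$ by $\Theta\psi\Theta^{-1}B_e$ on a fixed neighborhood of $0$.
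\end{lemma}

\begin{proof}
The points $f^n(\pi(\lambda^{-m}x_e))$ with $m,n\ge0$ form the homoclinic orbit of $e$. It accumulates only on $O$. In a punctured neighborhood of $p$ it consists of the points $\pi(\lambda^{-m}x_e)$. For large $m$, the point $z=\pi(\lambda^{-m}x_e)$ therefore lies on none of the orbits of $e_1,\dots,e_k$, and it occurs just once on the orbit of $e$. Put $\Theta=\lambda^m\pi^{-1}$, using the local inverse of $\pi$ at $p$. This local inverse depends only on the germ of $f$ along $O$.

For each of our excursions $a$ and for large $j$, the germ of $A^{-j}B_aA^{-j}$ at $0$ is a composition of inverse branches of $f$ along the orbit of $a$, read in the coordinate $\pi^{-1}$. The perturbation changes only the branch landing at $z$, which is composed with $\psi$.
\end{proof}

\begin{proof}[Proof of the genericity statements in Theorem \ref{thm:main}]
The triple $(x_e,c_e,D_e)$ is equivalent to the $2$-jet of $B_e$ at $0$. By Lemma \ref{lem:perturb}, any finite number of these triples can be varied freely and independently by $C^r$-small perturbations.

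A locked map has finitely many cheapest excursions, and we can lower the cost of exactly one of them. By the estimate in the proof of Lemma \ref{lem:open}, the remaining excursions stay more expensive. Thus $\cU\cap\expand^r(S^1)$ is open and dense.

The multiplier of a periodic orbit, in particular $\lambda$, can be varied without changing that of another given orbit. So each nontrivial relation forbidden by (R1), (R2) or (R4) holds, locally in $\cU$, only on a closed nowhere dense set. There are countably many such relations.

For (R3), drop the subscript $e_0$ and put $\varphi=c(B,\cdot)$. If $r\ge3$, then (R3) says that $\varphi''(0)+\frac12D^2\ne0$. This condition is open, and it is dense because Lemma \ref{lem:perturb} lets us vary the $3$-jet of $B$.

If $r=2$, put $t_m=\lambda^{-m}x$. Let $\cV_k$ be the open set of maps for which $|\varphi'(t_m)-D+\frac12D^2t_m|>|t_m|$ for some $m\ge k$. Given $\varepsilon>0$, take $m$ large. Choose $\psi$ so that $\Theta\psi\Theta^{-1}$ is $O(\varepsilon)$-close to the identity in $C^2$, is supported in a tiny interval around $B(t_m)$, and fixes that point with first derivative $1$ and second derivative $\varepsilon$. This leaves $x$ and $D$ unchanged and changes $\varphi'(t_m)$ by $-\varepsilon B'(t_m)$. Since $\varepsilon B'(t_m)>2|t_m|$, either the original map or the perturbed map lies in $\cV_k$. So each $\cV_k$ is dense, and (R3) holds on their intersection.
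\end{proof}

\appendix
\section{Periodic Orbits of Least Exponent}

\begin{theorem}\label{thm:periodic}
For $2\le r\le\infty$, the maps $f$ having a periodic orbit of exponent $\beta(f)$ are dense in $\expand^r(S^1)$.
\end{theorem}

We use the theorem of Gao and Shen \cite{GS}: for an analytic expanding circle map, every minimizing measure of an analytic potential has zero entropy, unless the potential is cohomologous to a constant. Step 2 below adapts a transversality argument of Tsujii \cite{Tsujii}. Gao, Shen and Zhang \cite{GSZ} used these two ingredients, and the finite branching which appears in Step 5, to solve the analogous problem for a fixed map and a varying potential. The semicontinuity argument in Step 1 follows an idea of Bernard \cite{Bernard}.

\begin{proof}
Suppose that no map in a nonempty open set $\cV\subset\expand^r(S^1)$ has such an orbit. Shrinking $\cV$, we may assume that on $\cV$ we have $f'\ge\gamma>1$, uniformly Lipschitz sub-actions, and a fixed point $z$ depending continuously on $f$. Let $\iota_0,\dots,\iota_{d-1}$ be the inverse branches of $f$ on $[z,z+1]$. Let $\sigma$ be the shift on $\{0,\dots,d-1\}^\Z$, and let $x(a)$ be the point with itinerary $a_0a_1\cdots$, the \emph{future} of $a$.

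\smallskip\noindent\emph{Step 1: the Aubry set.}
For a sub-action $V$, let $Z_V$ be the set of sequences $a$ with $\Phi_V(x(\sigma^ka))=0$ for all $k\in\Z$. It is a nonempty subshift, and all its invariant measures have exponent $\beta$. So it has no periodic points. Consequently the closed invariant set $x(Z_V)$ avoids all preimages of $z$ and has Lebesgue measure zero. Let $\Omega(f)$ be the chain recurrent set of $Z_V$.

This set does not depend on $V$. Indeed, if $V'$ is another sub-action, then $W=(V'-V)\circ x$ is nonincreasing along orbits in $Z_V$, and $W(Z_V)$ has measure zero. If $W(\sigma a)<W(a)$, a value between them which $W$ omits prevents fine chains from returning to $a$. Hence $\Omega(f)\subset Z_{V'}$. A chain recurrent set is chain recurrent in itself, so the claim follows.

A sequence of normalized sub-actions of maps $f_k\to f$ has a subsequence converging to a sub-action of $f$. Limits of chain recurrent points are chain recurrent. Thus $f\mapsto\Omega(f)$ is upper semicontinuous on $\cV$.

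Put
$$\eta(a,y)=\sum_{k\ge1}\frac{d}{dy}\log f'\big(\iota_{a_{-k}}\circ\dots\circ\iota_{a_{-1}}(y)\big).$$
This is continuous in $(f,a,y)$. Let $a\in\Omega(f)$. Summing $\Phi_V$ along the backward orbits of $y$ and of $x(a)$ prescribed by $a$ gives $V(y)-V(x(a))\le\int_{x(a)}^y\eta(a,\cdot)$. Adding two such inequalities, we obtain
\begin{equation}\label{eq:monotone}
\int_{x(a)}^{x(a')}\big(\eta(a,y)-\eta(a',y)\big)\,dy\ge0\qquad(a,a'\in\Omega(f)).
\end{equation}

\smallskip\noindent\emph{Step 2: transversality.}
Call $(a,a')$ a \emph{branching pair} if $a$ and $a'$ have the same future and $a_{-1}\ne a'_{-1}$. Every infinite subshift contains one. For such a pair put $\Delta(a,a')=\eta(a,x(a))-\eta(a',x(a))$. We show that, after shrinking $\cV$, we have $\Delta\ne0$ for all branching pairs in $\Omega(f)$ and all $f\in\cV$.

Take an analytic $f\in\cV$. By \cite{GS}, $\Omega(f)$ has zero topological entropy. For a branching pair in $\Omega(f)$ put $y_k=x(\sigma^{-k}a)$ and $y_k'=x(\sigma^{-k}a')$. Along a smooth family $f+tv$, points with fixed itinerary move with speed $O(\|v\|_\infty)$. Therefore
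$$\partial_t\Delta\big|_{t=0}=\sum_{k\ge1}\left(\frac{v''(y_k)}{f'(y_k)(f^k)'(y_k)}-\frac{v''(y_k')}{f'(y_k')(f^k)'(y_k')}\right)+O(\|v\|_{C^1}).$$
There are no periodic points in $\Omega(f)$, so $y_1$ differs from all other points in this sum. The derivative is thus nonzero if $v''(y_1)=1$, $|v''|\le1$, and $v$ has tiny support around $y_1$. By compactness there is a finite-dimensional family $f_t=f+\sum t_jv_j$ with $\nabla_t\Delta\ne0$ at $t=0$ for all branching pairs in $\Omega(f)$.

Let $\Lambda$ be the subshift of finite type defined by the words of length $\ell$ in $\Omega(f)$. For large $\ell$ we have $4h_{\mathrm{top}}(\Lambda)<\log\gamma$. Also, $|\nabla_t\Delta|$ is bounded below for all branching pairs in $\Lambda$ and all $t$ in a small ball. For one pair, the set of $t$ in this ball with $|\Delta|\le\varepsilon$ then has measure $O(\varepsilon)$. The symbols of index $|k|\le n$ determine $\Delta$ up to $O(\gamma^{-n})$, and there are $o(\gamma^n)$ choices of these symbols for a pair. So for almost every small $t$, $\Delta$ vanishes on no branching pair of $\Lambda$. This is an open condition on the map, and $\Omega(g)\subset\Lambda$ for all $g$ near $f$. The claim follows.

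Combining it with \eqref{eq:monotone} gives the following property. Let $(a,a')$ be a branching pair in $\Omega(f)$, ordered so that $\Delta>0$. Then there are cylinders $Y\ni a$ and $Y'\ni a'$, and a neighborhood $\mathcal N$ of $f$, such that
\begin{equation}\label{eq:order}
x(b)\le x(b')\quad\text{whenever }g\in\mathcal N,\ b\in\Omega(g)\cap Y,\ b'\in\Omega(g)\cap Y'.
\end{equation}

\smallskip\noindent\emph{Step 3: a persistent subshift.}
Take $\mathcal N$ from a countable base. For each triple $(Y,Y',\mathcal N)$ satisfying \eqref{eq:order}, consider the maps $g\in\mathcal N$ for which some $b\in\Omega(g)\cap Y$ and $b'\in\Omega(g)\cap Y'$ have the same future. By semicontinuity they form a closed subset of $\mathcal N$. These countably many sets cover $\cV$. By Baire's theorem, one of them contains a nonempty connected open set $\cV'$.

For $g\in\cV'$ the common future is unique, by \eqref{eq:order}. By semicontinuity it depends continuously on $g$. It lies in a totally disconnected space, so it is constant. The $\omega$-limit set of a sequence depends only on its future. Hence there is a nonempty subshift $K$ with $K\subset\Omega(g)$ for every $g\in\cV'$.

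\smallskip\noindent\emph{Step 4: cylinders have rational measure.}
Fix an analytic $f\in\cV'$, an invariant probability measure $\mu$ on $K$, and a cylinder $E$ in the future coordinates. We show that $\mu(E)\in\Q$.

By \cite{GS}, the number $p(n)$ of words of length $n$ in $K$ is $e^{o(n)}$. Among $p(n)+1$ consecutive iterates of a point of $K$, two begin with the same $n$ symbols. Closing up the segment between them gives a periodic measure $\mu_n$ of period at most $p(n)$. Let $\chi_g(\cdot)$ denote the Lyapunov exponent for $g$. Since $\Phi_V\circ x$ vanishes on $K$ and $V$ is Lipschitz,
\begin{equation}\label{eq:close}
|\chi_g(\mu_n)-\chi_g(\mu)|\le C\gamma^{-n}\qquad(g\in\cV').
\end{equation}

Now let $\Lambda$ be the subshift of finite type defined by the words of length $\ell$ in $K$. Take $\ell$ so large that $E$ is a union of cylinders of length $\ell$ and $x(\Lambda)$ avoids all preimages of $z$. For $n\ge\ell$, the measure $\mu_n$ is carried by $\Lambda$. Write $I_w$ for the interval of points whose itinerary begins with the word $w$. For each allowed word $w=w_0\cdots w_{\ell-1}$ define
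$$\iota_{w,t}=(1-t)\,\iota_{w_0}+t\,\alpha_w:\ I_{w_1\cdots w_{\ell-1}}\to I_w,\qquad 0\le t\le1.$$
Here $\alpha_w$ is an affine map into $I_w$, with slope $e^{-M-1}$ if the cylinder of $w$ lies in $E$ and slope $e^{-M}$ otherwise, for a large constant $M$.

These maps are analytic contractions with positive derivative. For $t$ in a complex neighborhood of $[0,1]$, they still contract small complex neighborhoods of the intervals into one another, and their derivatives have positive real part. The points they code depend holomorphically on $t$. So do the exponents $\chi_t(\cdot)$ of invariant measures on $\Lambda$, defined as the integrals of $-\log\iota_{w,t}'$. These exponents are uniformly bounded.

Each set $x(\Lambda)\cap I_w$ lies in the interior of $I_w$. So for small real $t$, the maps $\iota_{w,t}$ agree near $x(\Lambda)$ with the inverse branches of a $C^\infty$ map in $\cV'$. By \eqref{eq:close}, the bounded holomorphic functions $\chi_t(\mu_n)-\chi_t(\mu)$ are $O(\gamma^{-n})$ on a fixed real interval. By the two-constants theorem, they are exponentially small at $t=1$, where they equal $\mu_n(E)-\mu(E)$. The numbers $\mu_n(E)$ are rational with denominators $e^{o(n)}$, so consecutive ones eventually coincide. Thus $\mu(E)\in\Q$.

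\smallskip\noindent\emph{Step 5: the contradiction.}
Fix $y$. We claim that $b_{-1}$ takes at most one value as $b$ ranges over the points of $K$ with $x(b)$ slightly to the right of $y$. Otherwise there are sequences $b^j,b'^j\in K$ converging to a branching pair $(a,a')$, say with $\Delta>0$, such that $x(b^j)$ and $x(b'^j)$ decrease strictly to $y$. Then \eqref{eq:order} gives $x(b^j)\le x(a')=y$, which is absurd. The same holds on the left of $y$.

We can therefore divide $[z,z+1]$ into finitely many intervals $J_i$ such that over $J_i$, apart from finitely many points, only one symbol $b_{-1}=k_i$ occurs. After merging, adjacent intervals have different symbols. Regard $\mu$ as a measure on the circle. It has no atoms, because $K$ has no periodic points. Then $\mu(\iota_kJ_i)=0$ for $k\ne k_i$, and $\mu(\iota_{k_i}J_i)=\mu(J_i)$. Each end of $\iota_{k_i}J_i$ is a preimage of $z$ or borders a null interval. So $\iota_{k_i}J_i$ agrees with a finite union of cylinders up to a null set, and $\mu(J_i)\in\Q$ by Step 4.

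In the coordinate $y\mapsto\mu([z,y])$, the system $(f,\mu)$ is thus an exchange of finitely many intervals of rational lengths. Such an exchange has finite order. Hence $\mu$-almost every point is periodic, a contradiction.
\end{proof}

\end{document}
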